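\documentclass[12pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
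\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\DR}{\mathrm{DR}}

\title[Obstructions to compactifying $\mathcal{M}_{g,n}(\mathbb{P}^r,d)$]{Obstructions to normal crossings compactifications of $\mathcal{M}_{g,n}(\mathbb{P}^r,d)$ via curves with automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $d>2g-2$, the moduli space of maps $\M_{g,n}(\P^r,d)$ is smooth over $\Z$. We prove that it has no normal crossings compactification over $\Z$, modular or otherwise, for any $g\geq 3$ and $r\geq 1$. When $r\geq 4$, there is an obstruction at every odd prime up to $\exp(cg^{1/3})$. We also prove that for $g\geq 3$, no normal crossings compactification over $\C$ is logarithmically smooth over the moduli space of curves. The proofs apply Smith theory to vanishing cycles at curves with automorphisms.
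\end{abstract}

\maketitle

\section*{Introduction}

Write $\M_{g,n}(\P^r,d)$ for the stack of degree $d$ maps to $\P^r$ whose source is a smooth curve of genus $g$ with $n$ marked points. We assume throughout that
\[ n\geq 0,\qquad r\geq 1,\qquad d>2g-2 .\]
In this range the stack is smooth over $\Z$, with irreducible fibers. In genus zero, stable maps give a normal crossings compactification over $\Z$; see \cite{AO} for stable maps in mixed characteristic. Over $\C$, smooth modular compactifications have been constructed in genus one \cite{VZ, HL, RSPW} and in genus two \cite{HLN, BC}. Kannan and Song \cite{KS} use the genus one construction to determine the dual complex of $\M_{1,n}(\P^r,d)$, and they point out that no modular normal crossings compactification is known in arbitrary genus.

The Deligne--Mumford compactification of $\M_{g,n}$ suggests looking for one that works in all characteristics. We show that this is impossible from genus three on. Call a prime $p$ \textit{bad} for $\M_{g,n}(\P^r,d)$ if there is no normal crossings compactification over the ring of integers of any finite extension of $\Q_p$. The compactification may be any proper algebraic stack with finite diagonal (Definition \ref{defn:nc}). It need not be modular or projective, and it need not map to the Kontsevich space.

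\begin{customthm}{A}\label{thm:A}
Let $g\geq 3$. Then $\M_{g,n}(\P^r,d)$ has no normal crossings compactification over $\Z$. More precisely, every odd prime $p<g$ is bad, and the prime $2$ is bad when $g=3$.
\end{customthm}

One might hope to repair this by inverting $d!$, as one does for admissible covers. In large genus there are far too many bad primes for that.

\begin{customthm}{B}\label{thm:B}
There is an absolute constant $c>0$ such that, for $r\geq 4$, every odd prime
\[ p\leq \exp(cg^{1/3}) \]
is bad for $\M_{g,n}(\P^r,d)$.
\end{customthm}

Thus no construction for all genera can work in all characteristics exceeding a polynomial in $g$, $n$, $r$ and $d$. This already applies to the target $\P^4$, the ambient space of the quintic threefold.

The method also gives an obstruction over $\C$. The compactifications studied in \cite{KS} are logarithmically smooth over the moduli space of curves, and this property does not persist.

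\begin{customthm}{C}\label{thm:C}
Let $g\geq 3$, and let $\varphi:\M_{g,n}(\P^r,d)\to\M_{g,n}$ be the forgetful map over $\C$. The sheaves $R^i\varphi_!\F_2$ are not all locally constant. In particular, no normal crossings compactification of $\M_{g,n}(\P^r,d)$ over $\C$ is logarithmically smooth over $\Mbar_{g,n}$.
\end{customthm}

\begin{rem*}
Resolution of singularities gives a normal crossings compactification over $\Q$, so each mapping space has only finitely many bad primes. The word ``modular'' has no formal definition, and we do not claim to exclude every modular construction in characteristic zero. Our theorems say that any such construction has bad reduction at the primes above, and is not equisingular over $\M_{g,n}$.
\end{rem*}

\subsection*{Fixed loci and special line bundles}
By a theorem of de Jong and Oort, every normal crossings compactification maps to the coarse moduli space of stable curves. Its existence therefore forces the direct image of the constant sheaf on the mapping space to have no vanishing cycles at $p$. Computing this direct image would require control of all Brill--Noether loci in $\M_g$. We avoid this with Smith theory: the absence of vanishing cycles passes to spaces of maps which are equivariant for an automorphism of the curve. These spaces can be described on the quotient curve.

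Quotients of genus one give Theorems \ref{thm:A} and \ref{thm:C}. Quotients of higher genus give the following statement. Although only nonspecial line bundles occur in the definition of $\M_{g,n}(\P^r,d)$, a compactification in a single degree constrains special line bundles of every degree.

\begin{thm*}[Theorem \ref{thm:lifting}]
Suppose that the odd prime $p$ is not bad for $\M_{g,n}(\P^r,d)$. Let $X$ be a smooth curve over $\overline{\F}_p$ of genus $h$, where $2\leq h\leq g/14$, and let $L$ be a line bundle on $X$ with $h^0(L)\leq r$. Then $(X,L)$ lifts to characteristic zero with $h^0(L)$ unchanged.
\end{thm*}

Theorem \ref{thm:B} follows by applying this to a non-liftable space curve of genus $O((\log p)^3)$.

\subsection*{Related work}
The genus two constructions are due to Hu--Li--Niu \cite{HLN}, who expect their approach to extend to higher genus, and to Battistella--Carocci \cite{BC}. Song \cite{Song} has carried the topological study of the genus one space beyond its dual complex.

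The closest earlier negative result is Vakil's Murphy's law \cite{Vakil}, which produces arbitrary singularities on spaces of maps, including non-liftable points. It concerns the singularities of particular moduli spaces. Here the space is smooth, and the obstruction applies to all of its compactifications.

Stratifying tuples of sections by their base divisor is a standard technique \cite{Segal, GP, FW}. Kallel--Milgram \cite{KaMi} related the homology of spaces of maps from a fixed curve to its varieties of special divisors, and computed it for elliptic and hyperelliptic curves. Their work is the closest precedent for Theorem \ref{thm:C}. The bad prime $2$ in genus three should be compared with Bergstr\"om's observation that point counts of pointed hyperelliptic curves behave differently in characteristic two \cite{Bergstrom}. Smith theory for sheaves is due to Treumann \cite{Treumann}, with an \'etale version in \cite{RW}; we prove the special case that we need. The auxiliary curves in Section \ref{sec:curves} come from von Staudt's constructions, which also underlie \cite{Vakil}, and from linkage \cite{PS}.

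\subsection*{Further questions}
\begin{itemize}
\item \textit{Genus}: Do the mapping spaces in genus one and two have normal crossings compactifications over $\Z$?
\item \textit{Target}: Does Theorem \ref{thm:B} hold for $r=2$ or $r=3$? For $r=1$, is there a bad prime larger than $g$?
\item \textit{Cohomology}: At which primes is the $\ell$-adic cohomology of $\M_{g,n}(\P^r,d)$ over $\overline{\Q}$ ramified? Our obstructions are local on the moduli space of curves, and they do not decide this.
\end{itemize}

\section{Cohomological preliminaries}\label{sec:prelim}

We first fix the class of compactifications under consideration.

\begin{defn}\label{defn:nc}
A \textit{normal crossings compactification} of a stack $U$ over a ring $R$ is an open immersion $U\subset\overline{U}$ into a proper algebraic $R$-stack with finite diagonal, subject to the following condition. The stack $\overline{U}$ is covered by smooth charts $W$ with \'etale maps $(t_1,\dots,t_m):W\to\mathbb{A}^m_R$, such that the preimage of $U$ is $\{t_1\cdots t_a\neq 0\}$ for some $a$.
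\end{defn}

From now on, $R$ is the ring of integers of a finite extension $K$ of $\Q_p$. We fix a prime $\ell\in\{2,3\}$ different from $p$ and put $G=\Z/\ell$. Enlarging $R$, we assume that it contains the $\ell$th roots of unity. Schemes and stacks are separated and of finite type over $R$, except that Picard schemes and similar spaces are disjoint unions of such, one for each degree.

\subsection{Vanishing cycles}
For a constructible complex $\mathcal{K}$ on an $R$-scheme $S$, let $\Phi\mathcal{K}$ be its complex of vanishing cycles on the geometric special fiber \cite[XIII]{SGA7}. It is the cone of the map from the restriction of $\mathcal{K}$ to its nearby cycles. The functor $\Phi$ commutes with proper pushforward, smooth pullback, and tensoring with lisse sheaves. It kills lisse sheaves on smooth $R$-schemes.

\begin{defn}
A morphism of $R$-schemes $f:Y\to S$ is \textit{acyclic} if $\Phi Rf_!\F_\ell=0$.
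\end{defn}

We will use three formal properties.
\begin{enumerate}
\item[(a)] Acyclicity is local for the smooth topology on $S$, and passes to open and closed subschemes of $Y$.
\item[(b)] If $Y\to S$ is acyclic and $S\to S'$ is proper, then $Y\to S'$ is acyclic.
\item[(c)] If $S\to S'$ is quasi-finite and $Y\to S'$ is acyclic, then $Y\to S$ is acyclic.
\end{enumerate}
For (c), factor $S\to S'$ as an open immersion followed by a finite map, and note that a finite pushforward of a nonzero complex is nonzero.

\subsection{Trace functions}
Let $K_0(S)$ be the Grothendieck ring of constructible $\Q_\ell$-sheaves, and let $\LL$ be the class of $\Q_\ell(-1)$. For a scheme or Deligne--Mumford stack $f:Y\to S$, write $[Y]$ for the class of $Rf_!\Q_\ell$. This class is additive over stratifications of $Y$. It is unchanged by a morphism which is bijective on isomorphism classes of geometric points.

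Let $\F_q$ be a finite extension of the residue field, and let $F\in\mathrm{Gal}(\overline{K}/K)$ lift its geometric Frobenius. For $\mathcal{K}\in K_0(S)$ and $x\in S(\F_q)$, set
\[ \tau(\mathcal{K})(x)=\tau_F(\mathcal{K})(x):=\mathrm{Tr}\big(F,(\Phi\mathcal{K})_{\bar{x}}\big). \]
We write $\tau(Y)$ for $\tau([Y])$, and view the values as complex numbers by fixing an embedding of $\Q_\ell$. Under $\tau$, smooth pullback becomes pullback of functions. By the trace formula, proper pushforward becomes summation over the rational points of the fibers. Tensoring with a lisse sheaf becomes multiplication by its Frobenius trace. If $Y\to S$ is acyclic, then $\Phi Rf_!(\Z/\ell^m)=0$ for all $m$, and so $\tau(Y)=0$.

\subsection{Smith theory}

\begin{lem}\label{lem:smith}
Let $f:Y\to S$ be a $G$-equivariant morphism of quasi-projective $R$-schemes. If $f$ is acyclic, then so is the map of fixed loci $Y^G\to S^G$.
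\end{lem}

\begin{proof}
By (b) and (c), we may replace $S$ by $S/G$, and so assume that $G$ acts trivially on $S$. Let $f'$ and $f''$ be the restrictions of $f$ to $Y\smallsetminus Y^G$ and $Y^G$. At a geometric point $\bar{x}$ of the special fiber there is a triangle of complexes of $\F_\ell[G]$-modules
\[ (\Phi Rf'_!\F_\ell)_{\bar{x}}\to(\Phi Rf_!\F_\ell)_{\bar{x}}\to(\Phi Rf''_!\F_\ell)_{\bar{x}}\to . \]
The action on $Y\smallsetminus Y^G$ is free, so the pushforward of $\F_\ell$ to its quotient is locally free over $\F_\ell[G]$. Direct images with compact support and vanishing cycles preserve finite Tor-dimension \cite[XVII]{SGA4}, \cite[XIII]{SGA7}. Hence the first term has finite Tor-dimension. The middle term is zero, so the third term has finite Tor-dimension as well.

But the third term is a complex of vector spaces with trivial action, hence a direct sum of shifts of the trivial module. The trivial module has infinite Tor-dimension over $\F_\ell[G]$, so this term vanishes.
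\end{proof}

\section{Compactifications and equivariant maps}\label{sec:fixed}

In this section we show that a compactification makes certain morphisms acyclic, and we describe their fixed loci.

Assume $g\geq 2$, and choose a prime $\ell'\geq 5$ different from $p$. Let $M$ be the moduli scheme of smooth genus $g$ curves with a basis for the $\ell\ell'$-torsion of the Jacobian. It is smooth and quasi-projective over $R$. It is a Galois cover of $\M_g$ with group $\Gamma=\mathrm{GL}_{2g}(\Z/\ell\ell')$, and $M/\Gamma$ is open in the coarse space $\overline{M}_g$. Let $\cC\to M$ be the universal curve, with fiber powers $\cC^s$, and put
\[ P:=\Pic^d(\cC/M),\qquad Y_N:=\M_{g,0}(\P^N,d)\times_{\M_g}M .\]

\subsection{Consequences of a compactification}
We use the extension theorem of de Jong--Oort \cite{dJO}; see also \cite{Mochizuki}. It states that a family of smooth genus $g$ curves over the complement of a normal crossings divisor in a regular scheme extends to a family of stable curves, provided that it does so over the generic points of the divisor.

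\begin{lem}\label{lem:extension}
Let $\overline{U}$ be a normal crossings compactification of $U=\M_{g,n}(\P^r,d)$ over $R$. Then $U\to\overline{M}_g$ extends to $\overline{U}$. If $V\subset\overline{U}$ is the preimage of $M/\Gamma$, then $U\to P/\Gamma$ extends to a proper morphism $V\to P/\Gamma$.
\end{lem}

\begin{proof}
Take a chart $W$ as in Definition \ref{defn:nc}, and form $W'\to W$ by extracting $e$th roots of $t_1,\dots,t_a$. This is a finite flat cover, and $W'$ is smooth over $R$ with normal crossings boundary. The generic points of the boundary have residue characteristic zero. For sufficiently divisible $e$, stable reduction and Abhyankar's lemma therefore extend the family of unmarked curves over these points. It then extends to a stable curve over $W'$.

Over the open set where this curve is smooth, its total space is regular, so the pullback of $\cO_{\P^r}(1)$ extends to a line bundle. Thus both maps extend on the flat cover given by the schemes $W'$. The extensions descend, because the targets are separated and the preimage of $U$ is schematically dense in the overlaps. Finally, $V$ is proper over $M/\Gamma$, and hence over $P/\Gamma$.
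\end{proof}

\begin{prop}\label{prop:acyclic}
Suppose that $\M_{g,n}(\P^r,d)$ has a normal crossings compactification over $R$. For $1\leq N\leq r$ and $s\geq 0$, the morphisms
\[ Y_N\to P\qquad\text{and}\qquad Y_N\times_M\cC^s\to\overline{M}_g \]
are acyclic.
\end{prop}

\begin{proof}
Let $M_n\subset\cC^n$ be the complement of the diagonals. The scheme $U'=Y_r\times_MM_n$ is a finite \'etale cover of $U$. Let $\mathcal{V}$ be the pushforward of $\F_\ell$ along this cover, and let $j:U\to\overline{U}$ be the inclusion. The sheaf $\mathcal{V}$ is tame along the boundary, whose generic points have characteristic zero. Hence $\Phi j_!\mathcal{V}=0$ by \cite[XIII, 2.1.11]{SGA7}.

Let $S$ be $\overline{M}_g$ or $P/\Gamma$, and push $j_!\mathcal{V}$ forward along the corresponding proper map of Lemma \ref{lem:extension}. By proper base change for stacks \cite{Olsson}, the result has no vanishing cycles. It is the direct image with compact support of $\F_\ell$ from $U'$, as one sees by passing through the coarse space of the normalization of $\overline{U}$ in $U'$. So $U'\to S$ is acyclic.

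Next we remove the markings. Write $f:Y_r\to S$, and let $\mathcal{K}$ be the direct image with compact support of $\F_\ell$ along $U'\to Y_r$. We have shown that $\Phi Rf_!\mathcal{K}=0$. The level structure makes the cohomology sheaves of every $\cC^s\to M$ constant. By stratifying $\cC^n$, we see that those of $\mathcal{K}$ are iterated extensions of constant sheaves. The top one is $\F_\ell$, in degree $2n$. If a stalk of $\Phi Rf_!\F_\ell$ had its highest nonzero cohomology group in degree $i$, that group would therefore also occur in $\Phi Rf_!\mathcal{K}$, in degree $i+2n$. Hence $f$ is acyclic. Property (c) and the constancy of the cohomology of $\cC^s\to M$ now give both claims for $N=r$.

Finally, let $G$ act on the target alone, by scaling the last coordinate. The fixed locus in $Y_N$ is $Y_{N-1}$. Lemma \ref{lem:smith} gives the claims for all $N$ by descending induction.
\end{proof}

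\subsection{Equivariant quasimaps}\label{sec:quasimaps}
Fix a nontrivial character $\psi$ of $G$. Let $G$ act on $\P^N$ so that the first $N$ coordinates are invariant and the last one has weight $\psi$. Consider a family of smooth curves $C$ with faithful $G$-action over a base $T$. Let $\pi:C\to X$ be the quotient, and write $\tilde{b}$ for the reduced preimage of a branch point $b$.

On a geometric fiber, an invariant effective divisor and a $G$-linearized line bundle have unique expressions
\[ \pi^*D+\sum_b\lambda_b\tilde{b},\qquad \cL=\pi^*L\Big(\sum_b\lambda_b\tilde{b}\Big),\qquad 0\leq\lambda_b<\ell, \]
where $D$ is effective. The choices of $\lambda$ form a finite \'etale cover $\Sigma\to T$. Invariant effective divisors and linearized line bundles are thus parametrized by
\[ \cD=\Sym(X/T)\times_T\Sigma,\qquad \cA=\Pic(X/T)\times_T\Sigma .\]
A subscript will indicate the degree on $C$. Each $\cD_d$ and $\cA_d$ is smooth and proper over $T$. We write $L^+=L$ for the invariant part of $\pi_*\cL$, and $L^-$ for its part of weight $\psi$. For fixed $\lambda$, the line bundle $L^-\otimes(L^+)^{-1}$ is independent of $L$.

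\begin{defn}
Let $Q\to\cA$ parametrize nonzero elements of $H^0(L^+)^{\oplus N}\oplus H^0(L^-)$ up to scaling. Let $Q^\circ\subset Q$ be the open set where the corresponding sections generate $\cL$. Thus $Q^\circ_d$ is the space of equivariant degree $d$ maps $C\to\P^N$.
\end{defn}

The fibers of $Q\to\cA$ are projective spaces, so
\begin{equation}\label{eq:fibers}
1+(\LL-1)[Q]=\LL^{Nh^0(L^+)+h^0(L^-)}\qquad\text{in }K_0(\cA).
\end{equation}
The right side is defined by stratifying according to the exponent. The base divisor of a point of $Q$ is invariant. Hence multiplication of sections gives a morphism
\begin{equation}\label{eq:base}
\bigsqcup_{e=0}^d\cD_e\times_TQ^\circ_{d-e}\to Q_d
\end{equation}
which is bijective on geometric points.

\begin{rem}\label{rem:fixed}
Given an embedding $G\subset\Gamma$, the fixed scheme $M^G$ parametrizes $G$-curves with a compatible level structure, and is \'etale over the stack of $G$-curves. Let $G$ act on $Y_N$ through both $\Gamma$ and $\P^N$. Then $Y_N^G$ is the space $Q^\circ_d$ for the family over $T=M^G$.
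\end{rem}

\section{Covers of elliptic curves}\label{sec:elliptic}

We now prove Theorems \ref{thm:A} and \ref{thm:C}. In this section $N=1$, the quotient $X$ has genus one, and the branch points $b_1,\dots,b_s$ are ordered. There are two cases, and to each we attach an integer vector $a$:
\[
\begin{array}{llll}
\ell=2, & g\geq 3, & s=2g-2, & a=(1,\dots,1,-1,\dots,-1),\text{ with sum zero};\\
\ell=3, & g=3, & s=2, & a=(2,-2).
\end{array}
\]

\subsection{A criterion for vanishing cycles}
Let $Z\subset\cA$ be the closed locus where $L^+$ and $L^-$ are both trivial. At a point of $Z$, the two resulting sections of $\cL$ vanish only at ramification points, to orders less than $\ell$. Their ratio $v$ has weight $\psi$, and
\[ \mathrm{div}(v)=\sum a'_i\tilde{b}_i,\qquad 0<|a'_i|<\ell .\]
Then $v^\ell$ is a function on $X$ with divisor $\sum a'_ib_i$. It cannot have degree one, so $a'$ is a permutation of $a$. In particular $Z$ is contained in $\cA_{g-1}$.

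Conversely, a permutation $a'$ with $\sum a'_ib_i\sim 0$ determines both the $G$-cover, by extracting an $\ell$th root, and the point of $Z$ above it.

\begin{lem}\label{lem:criterion}
Let $\cX$ be an elliptic curve over a smooth $R$-scheme $S$. Let $T\to S$ carry a family of $G$-covers of $\cX_T$ as above, and suppose that $[T]\in K_0(S)$ is a combination of lisse sheaves. Let $x\in S(\F_q)$ have ordinary fiber $X$, with Frobenius eigenvalues $\alpha,\bar\alpha$. Suppose that there is a nonzero polynomial $\Theta$ such that
\[ \tau_{F^\nu}(Z)(x)=\Theta(\alpha^\nu,\bar\alpha^\nu)\qquad\text{for all }\nu\geq 1 .\]
Then for each $d\geq g-1$ there is a $\nu$ with $\tau_{F^\nu}(Q^\circ_d)(x)\neq 0$.
\end{lem}

\begin{proof}
On a genus one curve we have $h^0(L)=\max(\deg L,0)$, unless $L$ is trivial. The space $\cA$ is a disjoint union of copies of $\cX_T$. In each copy, the locus where $L^+$ is trivial is empty or a section over $T$, and the same holds for $L^-$. The two loci meet in $Z$, over which the fiber of $Q$ is $\P^1$. Therefore
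\[ \sum_d[Q_d]t^d=A(t)+(\LL-1)[Z]\,t^{g-1}\qquad\text{in }K_0(T)[[t]], \]
where the coefficients of $A(t)$ are combinations of lisse sheaves pulled back from $S$. The same is true of the coefficients of
\[ \sum_e[\cD_e]t^e=\Big(\frac{1-t^\ell}{1-t}\Big)^s\sum_k[\Sym^k\cX_T]\,t^{\ell k}. \]
By \eqref{eq:base}, the quotient of these two series is $\sum[Q^\circ_d]t^d$. Push forward to $S$ and apply $\tau$. The term $A(t)$ contributes nothing, by the assumption on $[T]$. Using the zeta function of $X$, we obtain
\[ \sum_d\tau(Q^\circ_d)(x)\,t^d=(\alpha\bar\alpha-1)\,\tau(Z)(x)\cdot\frac{t^{g-1}(1-t)^s(1-\alpha\bar\alpha t^\ell)}{(1-t^\ell)^{s-1}(1-\alpha t^\ell)(1-\bar\alpha t^\ell)} .\]

Regard the coefficient of $t^d$ in the last fraction as a polynomial in independent variables $\alpha,\bar\alpha$. Write $d-g+1=\ell k+\rho$ with $0\leq\rho<\ell$. After setting $\bar\alpha=0$, its leading term is $(-1)^\rho\binom{s}{\rho}\alpha^k$, so the polynomial is nonzero.

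The same calculation applies to $F^\nu$. Thus $\tau_{F^\nu}(Q^\circ_d)(x)$ is the value of a fixed nonzero polynomial at $(\alpha^\nu,\bar\alpha^\nu)$. Since $X$ is ordinary, $\alpha$ and $\bar\alpha$ are multiplicatively independent, and these points are Zariski dense in the plane.
\end{proof}

\subsection{Double ramification loci}
Let $S$ be the modular curve of full level $\ell'$ over $R$, with universal curve $\cX$. Let $\DR(a)\to S$ parametrize distinct points $b_1=0,b_2,\dots,b_s$ of $\cX$ satisfying $\sum a_ib_i=0$. Fix an ordinary point $x$ of the special fiber of $S$.

\begin{lem}\label{lem:DR}
Suppose that some subset of the entries of $a$ sums to $p$. After replacing $F$ by a power, there is a nonzero polynomial $\Theta$ with $\tau_{F^\nu}(\DR(a))(x)=\Theta(\alpha^\nu,\bar\alpha^\nu)$ for all $\nu\geq1$.
\end{lem}

\begin{proof}
We first consider the torsion scheme $\cX[e]$. Write $e=p^ke'$ with $p\nmid e'$. Over the completed strict local ring at $x$, with Serre--Tate coordinate $u$, the scheme $\cX[e]$ is a disjoint union of $(e')^2$ copies of
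\[ \bigsqcup_{i=0}^{p^k-1}\{z^{p^k}=u^i\} \]
by \cite[\S\S 8.7--8.9]{KaMa}. A monomial change of coordinates and Artin approximation show that the $i$th piece is \'etale locally $\mu_{\gcd(i,p^k)}\times\mathbb{A}^1$. Its vanishing cycles lie in degree zero and have rank $\gcd(i,p^k)-1$, and Galois acts on them through a finite group. Once $F$ is replaced by a suitable power, $\tau_{F^\nu}(\cX[e])(x)$ is therefore an integer $c_e\geq 0$ independent of $\nu$. It is positive exactly when $p\mid e$.

For a partition $\Pi$ of $\{1,\dots,s\}$, let $e_\Pi$ be the greatest common divisor of the sums of the $a_i$ over its blocks. Consider the locus where $b_1=0$, $\sum a_ib_i=0$, and the points in each block coincide. If $e_\Pi=0$, this locus is a power of $\cX$ and has no vanishing cycles. Otherwise it is isomorphic to $\cX^{|\Pi|-2}\times_S\cX[e_\Pi]$. M\"obius inversion on the partition lattice gives
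\[ \tau_{F^\nu}(\DR(a))(x)=\sum_{\Pi:\,e_\Pi\neq 0}\mu(\Pi)\,c_{e_\Pi}\big((1-\alpha^\nu)(1-\bar\alpha^\nu)\big)^{|\Pi|-2}. \]
The integer $\mu(\Pi)$ is nonzero, with sign $(-1)^{s-|\Pi|}$. Hence the terms with $|\Pi|=2$ cannot cancel each other. By hypothesis one of them has $e_\Pi=p$, so the polynomial is nonzero.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:C}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $p<g$ is odd, take $\ell=2$. If $p=2$ and $g=3$, take $\ell=3$. In both cases the hypothesis of Lemma \ref{lem:DR} holds.

Let $T\to S$ be the stack of $G$-covers of $\cX$ branched exactly at distinct points $b_1=0,b_2,\dots,b_s$. For each choice of local monodromies, it is a $G$-gerbe over the scheme of $\ell$th roots of the branch line bundle. This scheme extends to a finite \'etale cover of $\cX^{s-1}$. By inclusion--exclusion over the diagonals, $[T]$ is a combination of lisse sheaves.

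Our description of $Z$ shows that $[Z]$ is a positive multiple of $[\DR(a)]$ in $K_0(S)$. Lemmas \ref{lem:criterion} and \ref{lem:DR} now give
\begin{equation}\label{eq:nonzero}
\tau_{F^\nu}(Q^\circ_d)(x)\neq 0\qquad\text{for some }\nu .
\end{equation}

Suppose that $\M_{g,n}(\P^r,d)$ has a normal crossings compactification over $R$. Put $T'=T\times_{\M_g}M$ and $Q'=Q^\circ_d\times_TT'$. The $\ell'$-torsion of $X$ is the invariant part of the $\ell'$-torsion of the Jacobian of $C$, so it is trivialized by the level structure on $C$. It follows that each connected component of $T'$ is a connected component of $(\cC^s)^G$, for some embedding $G\subset\Gamma$. By Remark \ref{rem:fixed}, the part of $Q'$ above it is open and closed in $(Y_1\times_M\cC^s)^G$. Proposition \ref{prop:acyclic} and Lemma \ref{lem:smith} show that $Q'\to\overline{M}_g$ is acyclic.

Let $W$ be the closure of the image of $T'$ in $\overline{M}_g\times S$. It is proper over $S$, and we claim that it is quasi-finite over $\overline{M}_g$. Indeed, along a trait the $G$-action extends to the stable limit $C_0$. If the elliptic quotient has good reduction, then its reduction is a component of $C_0/G$. Since $\mathrm{Aut}(C_0)$ is finite, a given $C_0$ leaves finitely many possibilities.

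Properties (c) and (b) imply that $Q'\to S$ is acyclic. Since $Q'\to Q^\circ_d$ is a finite \'etale cover, the direct image with compact support of $\Q_\ell$ from $Q^\circ_d$ is a summand of the one from $Q'$. It therefore has no vanishing cycles, contradicting \eqref{eq:nonzero}.

This proves that the stated primes are bad. For every $g\geq 3$ they include $2$ or $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose that the sheaves are locally constant. Then they are locally constant for $n=0$ as well. By constructibility, this remains true over $\Z_p$ for some large odd prime $p$. Take $\ell=2$. For any smooth genus $g$ curve $C$ over $R$, the space of degree $d$ maps $C\to\P^r$ is then acyclic over $\mathrm{Spec}\,R$. As in Proposition \ref{prop:acyclic}, Lemma \ref{lem:smith} lets us replace $r$ by $1$. If $C$ has an involution, the same lemma shows that $Q^\circ_d$ is acyclic over $\mathrm{Spec}\,R$.

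Choose an elliptic curve over $R$ with ordinary reduction $X$. Since $g-1\geq 2$, after enlarging $R$ there is a function on $X$ with $g-1$ simple zeros and $g-1$ simple poles. Its square root defines a double cover of genus $g$. Lift the branch points to $R$ so that no relation $\sum a'_ib_i\sim 0$, with $a'$ a permutation of $a$, holds on the generic fiber. The double cover lifts with them, since $p$ is odd.

For this family $Z$ is finite, nonempty and contained in the special fiber. For a suitable $q$, the number $\tau_{F^\nu}(Z)=-|Z(\overline{\F}_p)|$ is thus a nonzero constant. Lemma \ref{lem:criterion}, with $T=S=\mathrm{Spec}\,R$, gives a contradiction.

Finally, a compactification which is logarithmically smooth over $\Mbar_{g,n}$ is smooth and proper over $\M_{g,n}$, with relative normal crossings boundary. This would make the sheaves locally constant.
\end{proof}

\section{Lifting special line bundles}\label{sec:lifting}

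The goal of this section is the following result.

\begin{thm}\label{thm:lifting}
Let $p$ be odd, and suppose that $\M_{g,n}(\P^r,d)$ has a normal crossings compactification over $R$. Let $X$ be a smooth curve over $\overline{\F}_p$ of genus $h$, with $2\leq h\leq g/14$, and let $L$ be a line bundle with $h^0(L)\leq r$. Then $(X,L)$ lifts to a discrete valuation ring of characteristic zero, with the same value of $h^0$ on the generic fiber.
\end{thm}

We keep these hypotheses throughout the section, and take $\ell=2$. Let $S$ be a fine moduli scheme of one-pointed genus $h$ curves with level structure, and let $\Pic_S$ be the Picard scheme of its universal curve. For $N\geq 0$, define a function on $\Pic_S(\F_q)$ by
\[ \phi_N:=\tau\big(\LL^{Nh^0}\big). \]
It is supported on the bundles with $h^0h^1\neq 0$, since $h^0$ is locally constant elsewhere. In degrees $0$ and $2h-2$, the jumping locus is a section over $S$, and so it is smooth. Hence $\phi_N$ vanishes outside the degrees $1,\dots,2h-3$.

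Choose a point of $S$ over a finite field with curve $X$, and let $o\in X$ be the marked point. We will show that, for large $q$ and $N\leq r$, the function $\phi_N$ vanishes on $\Pic(X)(\F_q)$. We use additive notation for line bundles.

\subsection{Two facts about curves over finite fields}
Put $J=\Pic^0(X)(\F_q)$. We extend characters of $J$ to $\Pic(X)(\F_q)$ by setting $\chi(o)=1$.

\begin{lem}\label{lem:largeq}
The following hold for all sufficiently large $q$.
\begin{enumerate}
\item If $2h<j\leq 2g$, every class in $\Pic^j(X)(\F_q)$ contains a closed point of degree $j$.
\item Let $\phi$ be a nonzero function on $\Pic^e(X)(\F_q)$, supported where $h^0h^1\neq 0$. There is a character $\chi$ of order greater than $2d$ with $\sum_L\phi(L)\chi(L)\neq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|J|\sim q^h$. By Weil's bound for character sums, there are $q^j/|J|+O(q^{j/2})$ points of $X(\F_{q^j})$ whose $j$ conjugates sum to a given class. Only $O(q^{j/2})$ points are defined over smaller fields. Since $j-h>j/2$, this proves (1).

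For each bundle in the support of $\phi$, either it or its Serre dual is effective of degree at most $h-1$. So the support has $O(q^{h-1})$ elements. The supports of a nonzero function and of its Fourier transform have sizes whose product is at least $|J|$. The sum in (2) is therefore nonzero for at least a constant times $q$ characters. At most $\sum_{m\leq 2d}m^{2h}$ characters have order at most $2d$, which proves (2).
\end{proof}

\subsection{Double covers}
Set $\beta=g-2h+1$, so that $\beta>12h$. Let $T\to S$ parametrize a reduced divisor $B$ of degree $2\beta$, a line bundle $\eta$ rigidified at $o$, and an isomorphism $\eta^{\otimes2}\cong\cO(B)$. These data define a double cover $C$ of genus $g$. The map from $T$ to the stack of $G$-curves is smooth, since deforming a tame cover is the same as deforming its base and branch divisor.

For $1\leq N\leq r$, form the spaces of Section \ref{sec:quasimaps} over $T$. The morphism $Q^\circ_d\to\cA_d$ is acyclic. Indeed, for the families over the schemes $M^G$ this follows from Proposition \ref{prop:acyclic}, Lemma \ref{lem:smith} and property (c), because $\cA_d\to P^G$ is finite. Property (a) gives the statement over $T$.

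A point of $\cA$ is a decomposition $B=B_0+B_1$ together with a bundle $\cL=\pi^*L(\tilde{B}_1)$. Its two parts are
\[ L^+=L,\qquad L^-=L-\eta+B_1 .\]
Subtracting $\pi^*D$ from $\cL$ subtracts $D$ from both parts. Subtracting $\tilde{B}_0$ replaces $L^+$ by $L^+-B_0$ and fixes $L^-$. Subtracting $\tilde{B}_1$ replaces $L^-$ by $L^--B_1$ and fixes $L^+$.

\begin{lem}\label{lem:relation}
Let $B_0$ and $B_1$ be distinct closed points of $X_{\F_q}$ with $B_0+B_1\sim 2\eta$, where $\eta\in\Pic^\beta(X)(\F_q)$. Let $L\in\Pic(X)(\F_q)$ satisfy $2\deg L+\deg B_1=d$. Then for $1\leq N\leq r$,
\[ \sum_D\mu(D)\big(\phi_N(L-D)-\phi_N(L-D-B_0)\big)\big(q^{h^0(L^--D)}-q^{h^0(L^--D-B_1)}\big)=0 .\]
Here $D$ runs over the effective divisors of $X_{\F_q}$ disjoint from $B_0+B_1$, and $\mu$ is the M\"obius function.
\end{lem}

\begin{proof}
We first show that $(L^+,L^-):\cA\to\Pic_S\times_S\Pic_S$ is smooth. We have $2(L^--L^+)\sim B_1-B_0$, and multiplication by $2$ is \'etale. The differential of $(B_0,B_1)\mapsto B_1-B_0$ is, up to signs, dual to the restriction $H^0(\omega_X)\to H^0(\omega_X|_B)$. This restriction is injective because $2\beta>2h-2$.

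Next, $\LL^{h^0}=1+(\LL-1)[\Sym]$ on $\Pic_S$, and each symmetric power is smooth over $S$ and proper over $\Pic_S$. Applying $\tau$ to \eqref{eq:fibers}, and using smooth pullback and proper pushforward, we find
\[ (q-1)\,\tau(Q)(\cL)=\phi_N(L^+)\,q^{h^0(L^-)} .\]

The projection $\cD_e\times_T\cA\to\cA$ is smooth, and the addition map is proper. So \eqref{eq:base} gives
\[ \tau(Q)(\cL)=\sum_E\tau(Q^\circ)(\cL-E), \]
where $E$ runs over the rational invariant effective divisors on $C$. These form the free commutative monoid on $\tilde{B}_0$, $\tilde{B}_1$ and the pullbacks of the other closed points of $X_{\F_q}$. By M\"obius inversion, the sum in the statement equals $(q-1)\tau(Q^\circ)(\cL)$. It vanishes because $\cL$ has degree $d$.
\end{proof}

\subsection{Varying the branch divisor}
Although $d$ is fixed, we are free to vary the classes and degrees of $B_0$ and $B_1$. This gives enough relations to determine $\phi_N$.

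\begin{prop}\label{prop:phi}
For large $q$ and $1\leq N\leq r$, the function $\phi_N$ vanishes on $\Pic(X)(\F_q)$.
\end{prop}

\begin{proof}
Suppose not. By Lemma \ref{lem:largeq}(2), there is a character $\chi$ of order greater than $2d$ such that
\[ \hat\phi(t):=\sum_L\phi_N(L)\chi(L)t^{\deg L} \]
is nonzero. It is a polynomial of degree at most $2h-3$. By Weil's theorem, the $L$-function
\[ \Lambda(t):=\sum_{D\geq 0}\chi(D)t^{\deg D} \]
is a polynomial of degree $2h-2$, whose roots have absolute value $q^{-1/2}$.

Fix an integer $j\equiv d\pmod 2$ with
\begin{equation}\label{eq:range}
2h+1\leq j\leq\beta-2h+2 .
\end{equation}
Put $i=2\beta-j$ and $k=(d-i)/2$. Then $i>j$ and $0\leq k\leq d$. By Lemma \ref{lem:largeq}(1), we can choose closed points $B_0$ and $B_1$ in arbitrary classes of $jo+2J$ and $io+2J$. Their sum is twice a rational class, so Lemma \ref{lem:relation} applies to every $L$ of degree $k$.

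In a nonzero term of that relation, the integer $e=\deg(L-D)$ satisfies $1\leq e\leq 2h-3+j$. By \eqref{eq:range},
\[ \deg(L^--D)=e+\beta-j>2h-2,\qquad \deg(L^--D-B_1)=e-\beta<0 .\]
The last factor of the term is therefore $q^{e+\kappa}-1$, where $\kappa=\beta-j+1-h$. Multiply the relation by $\chi(L)$ and sum over $L$. With $y=\chi(B_0)$ and $z=\chi(B_1)$, the result is
\[ [t^k]\ \frac{q^\kappa(1-yq^jt^j)\,\hat\phi(qt)-(1-yt^j)\,\hat\phi(t)}{\Lambda(t)(1-yt^j)(1-zt^i)}=0, \]
where $[t^k]$ extracts the coefficient of $t^k$.

The left side is a polynomial in $y$ and $z$, of degree at most $k$ in each. As $B_0$ and $B_1$ vary, $y$ and $z$ independently take more than $d$ values. Hence the polynomial is zero, and we may set $y=z=0$. Writing $\kappa=\kappa_0-2k$, where $\kappa_0=d-\beta+1-h$ is independent of $j$, we obtain
\[ [t^k]\left(q^{\kappa_0}\frac{\hat\phi(t/q)}{\Lambda(t/q^2)}-\frac{\hat\phi(t)}{\Lambda(t)}\right)=0 .\]

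As $j$ runs through \eqref{eq:range}, this holds for at least $4h$ consecutive values of $k$. The rational function in parentheses vanishes at infinity and has a denominator of degree $4h-4$. Its coefficients satisfy a linear recurrence of that order, which can be run in both directions. So the function is zero.

The poles of its first term have absolute value $q^{3/2}$, and those of its second term have absolute value $q^{-1/2}$. Thus $\hat\phi/\Lambda$ has no poles. Since $\deg\hat\phi<\deg\Lambda$, we get $\hat\phi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
Let $m=h^0(L)$, and choose a large $q$ such that $L$ is defined over $\F_q$. Let $W_b\subset\Pic_S$ be the locus where $h^0=b$. For $b>m$, it misses a neighborhood of $L$. Therefore
\[ \phi_N(L)=\sum_{b=0}^mq^{Nb}\,\tau(W_b)(L). \]
The left side vanishes for $N=0$ because $\Pic_S$ is smooth, and for $1\leq N\leq m$ by Proposition \ref{prop:phi}. The Vandermonde determinant gives $\tau(W_m)(L)=0$.

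If $L$ were not in the closure of the generic fiber of $W_m$, the nearby cycles of $W_m$ would vanish at $L$, and we would have $\tau(W_m)(L)=-1$. So $L$ lies in this closure, which provides the lift.
\end{proof}

\section{Space curves and large bad primes}\label{sec:curves}

To deduce Theorem \ref{thm:B}, we need a non-liftable line bundle with at most four sections on a curve of small genus. In this section $p$ is odd, and we work over $\overline{\F}_p$. A \textit{lift} is a flat deformation over a complete discrete valuation ring $R'$ of characteristic zero with this residue field. Implied constants are absolute.

\begin{prop}\label{prop:spacecurve}
There is a smooth connected linearly normal curve $X\subset\P^3$ of genus $O((\log p)^3)$ which has no lift as a subscheme of $\P^3$.
\end{prop}

We start with a configuration of lines, double some of the lines so that the incidences persist under deformation, and then link to a smooth curve.

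\subsection{Configurations of lines}

\begin{lem}\label{lem:lines}
There are disjoint sets $\mathsf{A}$ and $\mathsf{E}$ of lines in $\P^3$ with the following properties.
\begin{enumerate}
\item Two lines in the same set are disjoint.
\item The number $\nu$ of lines and the number $\delta$ of intersection points are $O(\log p)$.
\item The lines cannot be lifted so that all intersecting pairs still meet on the generic fiber.
\end{enumerate}
\end{lem}

\begin{proof}
We begin in the plane, over $\Z$. Take the frame consisting of $(0,0)$, $(1,1)$ and the points at infinity of the two axes. By joining points and intersecting lines, construct the lines $y=x$, $y=x+1$ and $y=2x$. From a point $(b,b)$, a vertical line followed by a horizontal line produces either $(b+1,b+1)$ or $(2b,2b)$. We can therefore reach $(p,p)$ in $O(\log p)$ steps. Each step joins two points, or intersects two lines, which remain distinct modulo $p$.

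Reduce this configuration modulo $p$. Its affine lines have only four slopes, so it has $O(\log p)$ incidences. In a lift preserving the incidences we may normalize the frame, and then every point and line agrees with its integral version, by induction. But $(p,p)$ and $(0,0)$ are the same point of the reduced configuration. This forces $p=0$, so there is no such lift.

After a general projective transformation, all points lie in $\mathbb{A}^2$, no two points share a coordinate, and each line $H$ is the graph of an invertible affine map. Choose skew lines $A_1=\P(V_1)$ and $A_2=\P(V_2)$ in $\P^3=\P(V_1\oplus V_2)$, and regard $\mathbb{A}^2$ as an open subset of $A_1\times A_2$. A point $z\in A_1\times A_2$ determines a line $E_z$ meeting $A_1$ and $A_2$. Let $\mathsf{E}$ consist of the $E_z$ for the points of the configuration and for $z=(\infty,\infty)$. These lines are pairwise disjoint.

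The lines skew to $A_1$ and $A_2$ are the graphs of isomorphisms $\theta:V_1\to V_2$. Such a line meets $E_{(x,y)}$ exactly when $\theta(x)=y$. For each $H$, choose a line $A_H$ whose isomorphism induces the affine map of $H$. By rescaling the isomorphisms generally, we make the $A_H$ pairwise disjoint. Let $\mathsf{A}$ consist of $A_1$, $A_2$ and the $A_H$.

Given a lift as in (3), choose coordinates on the lifts of $A_1$ and $A_2$ so that the lift of $E_{(\infty,\infty)}$ meets both at infinity. Reversing the construction then lifts the plane configuration, which is impossible.
\end{proof}

\subsection{Doubling the lines}
Let $Y_0$ be the union of the lines, a nodal curve. The ideal of a union of $\nu$ linear subspaces is $\nu$-regular \cite{DS}. Set $m=2\nu+\delta+1$.

A general surface $\Sigma$ of degree $m$ containing $Y_0$ is smooth. Away from $Y_0$ this is Bertini's theorem, since the linear system is very ample there. Along the smooth locus of $Y_0$, a general section of the globally generated rank two twisted conormal bundle has no zeros. At each node, the ideal contains a function with nonzero differential.

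On $\Sigma$, consider the divisor
\[ Y=\sum_{E\in\mathsf{E}}E+2\sum_{A\in\mathsf{A}}A .\]
The nilradical of $\cO_Y$ is $\cN=\bigoplus_A\cN_A$, where $\cN_A=\cO_\Sigma(-Y_0)|_A$. Since $A^2=2-m$, and $A$ meets fewer than $\nu$ other lines,
\begin{equation}\label{eq:chi}
\deg\cN_A\leq m,\qquad\chi(\cN_A)\geq m-\nu=\nu+\delta+1 .
\end{equation}

\begin{lem}\label{lem:nolift}
The subscheme $Y\subset\P^3$ has no lift.
\end{lem}

\begin{proof}
Let $\cY$ be a lift. After extending $R'$, we may assume that the components of its generic fiber are geometrically irreducible. A nonreduced component has multiplicity two, and its underlying curve specializes to a sum of distinct lines of $\mathsf{A}$. The specialization is connected, so it is a single line. Let $\mathsf{A}'\subset\mathsf{A}$ be the set of lines which arise in this way.

The scheme $\cY$ is Cohen--Macaulay, and $\cY_{\mathrm{red}}$ is flat over $R'$. The nilradical of $\cO_{\cY}$ therefore reduces to a subsheaf of $\cN$ whose support is the union of the lines in $\mathsf{A}'$. Its Euler characteristic is at most $\sum_{A\in\mathsf{A}'}\chi(\cN_A)$. The reduced generic fiber has at most $2\nu$ components, so its Euler characteristic is at most $2\nu$. Hence
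\[ \nu-\delta+\sum_{A\in\mathsf{A}}\chi(\cN_A)=\chi(\cO_Y)\leq 2\nu+\sum_{A\in\mathsf{A}'}\chi(\cN_A). \]
By \eqref{eq:chi}, we must have $\mathsf{A}'=\mathsf{A}$.

The remaining components specialize to the disjoint lines of $\mathsf{E}$. Thus the reduced components of $\cY$ are lifts of the individual lines. A Cohen--Macaulay local scheme is connected in codimension one \cite{Hartshorne}. At a node of $Y_0$, the two components of $\cY$ therefore meet in a curve, and so they meet on the generic fiber. This contradicts Lemma \ref{lem:lines}.
\end{proof}

\begin{lem}\label{lem:regularity}
The ideal sheaf $\cI_Y$ is $(m+4\nu+1)$-regular.
\end{lem}

\begin{proof}
We use the sequence $0\to\cI_Y\to\cI_{Y_0}\to\cN\to 0$. It suffices to show that $H^0(\cI_{Y_0}(t))\to H^0(\cN(t))$ is surjective for $t\geq m+4\nu$.

Fix $A\in\mathsf{A}$. The product of $\cI_{Y_0}$ with the ideals of the other lines of $\mathsf{A}$ is globally generated after twisting by $2\nu$. It maps onto $\cN_A$, and to zero in the other summands. Its sections give two coprime binary forms in $H^0(\cN_A(2\nu))$, of degree $e\leq m+2\nu$. Their multiples span all binary forms of any degree at least $2e-1$, which gives the required surjectivity.
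\end{proof}

\subsection{Linking to a smooth curve}

\begin{proof}[Proof of Proposition \ref{prop:spacecurve}]
Put $b=m+4\nu+4=O(\log p)$. Choose general forms $F_1,F_2\in H^0(\cI_Y(b))$, and let $X$ be the curve linked to $Y$ by the complete intersection $W=V(F_1,F_2)$.

Away from $Y$, the curve $X$ is smooth by Bertini's theorem. At a point $y\in Y$, choose sections $f_1,f_2$ of $\cI_Y(b-1)$ which generate the ideal locally. Since $Y$ lies on a smooth surface, we can arrange that $df_1\neq 0$ at $y$. Write $F_i=\sum_j u_{ij}f_j$ locally. Then $X$ is cut out by $F_1$, $F_2$ and $\det(u_{ij})$.

The condition $y\in X$ defines an irreducible hypersurface in the space of pairs $(F_1,F_2)$. On this hypersurface, the three equations generically have Jacobian of rank at least two at $y$. To see this, take $F_1=l_1f_1$ and $F_2=l_2f_2$, with linear forms such that $l_1(y)\neq 0$, $l_2(y)=0$, and $dl_2$ is independent of $df_1$. Being singular at $y$ is therefore a condition of codimension at least two. Since $Y$ has dimension one, the general $X$ is smooth.

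By linkage \cite{PS} and Lemma \ref{lem:regularity},
\[ H^1(\cI_X(t))\cong H^1(\cI_Y(2b-4-t))^\vee=0\qquad\text{for }t\leq b .\]
The cases $t=0$ and $t=1$ show that $X$ is connected and linearly normal. Its genus is at most the arithmetic genus of $W$, which is less than $b^3$.

Suppose that $\cX$ lifts $X$. The vanishing for $t=b$ lets us lift $F_1$ and $F_2$ to forms vanishing on $\cX$. They define a flat complete intersection $\mathcal{W}$. Since $\mathcal{W}$ is Gorenstein and $\cX$ is Cohen--Macaulay of the same dimension, $\mathcal{E}xt^1_{\mathcal{W}}(\cO_{\cX},\cO_{\mathcal{W}})=0$. The reduction of the ideal $\mathcal{H}om(\cO_{\cX},\cO_{\mathcal{W}})\subset\cO_{\mathcal{W}}$ is therefore $\mathcal{H}om(\cO_X,\cO_W)$, which is the ideal of $Y$ in $W$. So this ideal defines a lift of $Y$, contradicting Lemma \ref{lem:nolift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
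Let $X$ be the curve of Proposition \ref{prop:spacecurve}, let $h$ be its genus, and put $L=\cO_X(1)$. Then $h^0(L)\leq 4\leq r$. In a lift of $(X,L)$ with $h^0$ unchanged, all sections would lift, and so would the embedding in $\P^3$. Hence there is no such lift. In particular $L$ is special, and $h\geq 2$.

By Theorem \ref{thm:lifting}, the prime $p$ is bad whenever $g\geq 14h$. Since $h=O((\log p)^3)$, this inequality holds for all odd $p\leq\exp(cg^{1/3})$, for a suitable absolute constant $c>0$.
\end{proof}

\begin{thebibliography}{RSPW19}

\bibitem[AO01]{AO} D.~Abramovich and F.~Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. \textbf{276} (2001).

\bibitem[BC23]{BC} L.~Battistella and F.~Carocci, \emph{A smooth compactification of the space of genus two curves in projective space: via logarithmic geometry and Gorenstein curves}, Geom. Topol. \textbf{27} (2023).

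\bibitem[Ber09]{Bergstrom} J.~Bergstr\"om, \emph{Equivariant counts of points of the moduli spaces of pointed hyperelliptic curves}, Doc. Math. \textbf{14} (2009).

\bibitem[dJO97]{dJO} A.~J. de Jong and F.~Oort, \emph{On extending families of curves}, J. Algebraic Geom. \textbf{6} (1997).

\bibitem[DS02]{DS} H.~Derksen and J.~Sidman, \emph{A sharp bound for the Castelnuovo--Mumford regularity of subspace arrangements}, Adv. Math. \textbf{172} (2002).

\bibitem[FW16]{FW} B.~Farb and J.~Wolfson, \emph{Topology and arithmetic of resultants, I}, New York J. Math. \textbf{22} (2016).

\bibitem[GP06]{GP} E.~Getzler and R.~Pandharipande, \emph{The Betti numbers of $\overline{\mathcal{M}}_{0,n}(r,d)$}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[Har62]{Hartshorne} R.~Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. \textbf{84} (1962).

\bibitem[HL10]{HL} Y.~Hu and J.~Li, \emph{Genus-one stable maps, local equations, and Vakil--Zinger's desingularization}, Math. Ann. \textbf{348} (2010).

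\bibitem[HLN]{HLN} Y.~Hu, J.~Li and J.~Niu, \emph{Genus two stable maps, local equations and modular resolutions}, arXiv:1201.2427.

\bibitem[KM85]{KaMa} N.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. 108, Princeton University Press, 1985.

\bibitem[KM97]{KaMi} S.~Kallel and R.~J. Milgram, \emph{The geometry of the space of holomorphic maps from a Riemann surface to a complex projective space}, J. Differential Geom. \textbf{47} (1997).

\bibitem[KS24]{KS} S.~Kannan and T.~D. Song, \emph{The dual complex of $\mathcal{M}_{1,n}(\mathbb{P}^r,d)$ via the geometry of the Vakil--Zinger moduli space}, arXiv:2411.03518.

\bibitem[Moc99]{Mochizuki} S.~Mochizuki, \emph{Extending families of curves over log regular schemes}, J. Reine Angew. Math. \textbf{511} (1999).

\bibitem[Ols05]{Olsson} M.~Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. \textbf{198} (2005).

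\bibitem[PS74]{PS} C.~Peskine and L.~Szpiro, \emph{Liaison des vari\'et\'es alg\'ebriques. I}, Invent. Math. \textbf{26} (1974).

\bibitem[RSPW19]{RSPW} D.~Ranganathan, K.~Santos-Parker and J.~Wise, \emph{Moduli of stable maps in genus one and logarithmic geometry, I}, Geom. Topol. \textbf{23} (2019).

\bibitem[RW22]{RW} S.~Riche and G.~Williamson, \emph{Smith--Treumann theory and the linkage principle}, Publ. Math. IH\'ES \textbf{136} (2022).

\bibitem[Seg79]{Segal} G.~Segal, \emph{The topology of spaces of rational functions}, Acta Math. \textbf{143} (1979).

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem[SGA7]{SGA7} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer, 1973.

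\bibitem[Son26]{Song} T.~D. Song, \emph{Topology of the Vakil--Zinger moduli space}, arXiv:2602.16103.

\bibitem[Tre19]{Treumann} D.~Treumann, \emph{Smith theory and geometric Hecke algebras}, Math. Ann. \textbf{375} (2019).

\bibitem[Vak06]{Vakil} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006).

\bibitem[VZ08]{VZ} R.~Vakil and A.~Zinger, \emph{A desingularization of the main component of the moduli space of genus-one stable maps into $\mathbb{P}^n$}, Geom. Topol. \textbf{12} (2008).

\end{thebibliography}

\end{document}
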